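\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\dd}{\mathsf d}
\newcommand{\gf}{\mathsf g}
\newcommand{\M}{\mathcal M}
\newcommand{\I}{\mathcal I}
\newcommand{\HH}{\mathcal H}
\newcommand{\cone}{\mathcal C}
\newcommand{\ZZ}{\mathfrak Z}
\newcommand{\fa}{\mathfrak a}

\begin{document}
\numberwithin{equation}{section}
\setcounter{tocdepth}{2}
\title[Plancherel formula for complex spherical varieties]{Plancherel decomposition of complex spherical varieties and the relative local Langlands conjecture}
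\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sakellaridis and Venkatesh conjectured that the $L^2$-spectrum of a spherical variety $X$ over a local field is described by tempered parameters into a dual group attached to $X$. This conjecture is what defines the local factors in the expected Euler factorization of automorphic periods.

We prove it for every spherical variety over the complex numbers. It follows from an explicit Plancherel formula, the same for all $X$, whose density is the squared absolute value of the Weyl dimension polynomial.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines the spectral decomposition of $L^2(X)$ for an arbitrary spherical homogeneous space $X=H\backslash G$ of a complex reductive group.

The motivation is the principle put forward in \cite{SV} for period integrals, and in \cite{S3} for Howe duality. It says that the square of an Eulerian automorphic functional is, up to a rational number, the product of the hermitian forms $J^{\mathrm{Planch}}$ which appear in the local Plancherel formulas. To define those forms one needs the \emph{relative local Langlands conjecture} \cite[Conjecture 16.2.2]{SV}, which predicts a decomposition
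\begin{equation}\label{conj}
L^2(X)=\int_{[\varphi]}\mathcal H_\varphi\,\mu(\varphi).
\end{equation}
Here $\varphi$ ranges over tempered parameters into the dual group $\check G_X$, the measure $\mu$ is in the natural class, and $\mathcal H_\varphi$ is a sum of members of the Arthur packet obtained from $\varphi$ through a map $\check G_X\times\SL_2\to\check G$.

To state the result, let $P=LU$ be the stabilizer of the open Borel orbit $X^\circ\simeq A_X\times U$, where $A_X$ is a torus quotient of $L$. Write $I(\chi)$ for the representation obtained by normalized induction from a character $\chi(a)=a^\lambda\bar a^{\lambda'}$ of $A_X$. Integration over $X^\circ$ against $\chi$, continued meromorphically, is a morphism $\M_\chi$ from test half-densities on $X$ to $I(\chi^{-1})$. Set
\begin{equation}\label{weyl}
\dd(\lambda)=\prod_{\beta\in\Phi(U)}\frac{\langle\lambda+\rho_L,\check\beta\rangle}{\langle\rho,\check\beta\rangle}.
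\end{equation}
This is Weyl's dimension polynomial at the highest weight $\lambda-\rho_P$, where $\rho=\rho_L+\rho_P$. The main result (Theorem \ref{main}) is that, for quasi-affine $X$,
\[
\|\phi\|^2=\int_{\widehat{A_X}}\|\dd(\lambda)\M_\chi\phi\|^2\,d\chi
\qquad\text{and}\qquad
L^2(X)\simeq\int_{\widehat{A_X}/W_X}I(\chi)\,d\chi,
\]
where $W_X$ is the little Weyl group. Conjecture \eqref{conj} over $\CC$ follows, for all $X$. The subgroup $H$ need not be reductive or unimodular, $X$ need not be wavefront, and $L^2(X)$ need not be tempered.

For the group case this is the formula of Gelfand--Naimark and Harish-Chandra \cite{HC}. The spectrum of symmetric spaces is known by work of Oshima, van den Ban--Schlichtkrull \cite{BS} and Delorme \cite{De}, and other families have been treated by Howe duality \cite{GG}. For general real spherical spaces, Delorme, Knop, Kr\"otz and Schlichtkrull \cite{DKKS} reduce the problem to the discrete series of boundary degenerations, and Kuit and Sayag \cite{KS} describe the most continuous part. There are also general results on infinitesimal characters of discrete series \cite{KKOS}, on the asymptotic support of the Plancherel measure \cite{HO}, and on temperedness \cite{BK}. To my knowledge, these results leave open the existence of lower-dimensional spectrum at small or singular parameters. The theorem shows that over $\CC$ there is none.

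The proof does not use the general Plancherel theory just mentioned. As in one of the classical proofs of Fourier inversion, I show that the proposed spectral integral commutes with multiplication by regular functions, and is therefore a multiple of the inner product. Section \ref{sec:conj} contains the precise statement. In section \ref{sec:eigen} I show that the commutator with a regular function is a telescoping sum, in which $\lambda$ is shifted and $\lambda'$ is not. Section \ref{sec:poles} proves that the poles of $\M_\chi$ which could obstruct the telescoping are cancelled by zeros of $\dd$; this step uses the classification of spherical roots. Section \ref{sec:planch} carries out the contour shift. The near independence of $\lambda$ and $\lambda'$ is essential, and I prove nothing about other local fields.

Several ingredients have a history. The horospherical method is due to Gelfand and Graev \cite{GGV}, and the dimension polynomial occurs in Gindikin's inversion formula for compact symmetric spaces \cite{Gi}. The functional equations of $\M_\chi$, and their computation along Borel orbits, follow Knop \cite{K4} and the $p$-adic work of Sakellaridis \cite{S1,S2}. The Casimir argument in Lemma \ref{cartan} is adapted from Vogan \cite[\S8]{Vo}.

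\section{The relative local Langlands conjecture over $\CC$}\label{sec:conj}

\subsection{Invariants of a spherical variety}

Let $G$ be a connected complex reductive group, with Borel subgroup $B$, maximal torus $T\subset B$ and Weyl group $W$. Let $X=H\backslash G$ have an open $B$-orbit $X^\circ=x_0B$, with stabilizer $P=LU$. We choose $L\supset T$ so that the stabilizer $L_0$ of $x_0$ in $P$ lies between $[L,L]$ and $L$. With $A_X=L/L_0$, the map $(a,u)\mapsto x_0au$ identifies $A_X\times U$ with $X^\circ$ \cite{K2}.

Let $\Lambda$ be the character lattice of $A_X$, and $\fa^*=\Lambda\otimes\CC$. For $\mu\in\Lambda$, let $f_\mu$ be the rational function $x_0au\mapsto a^\mu$. The group $W_X$ is generated by the reflections $s_\gamma$ in the spherical roots $\gamma$. We regard it as a subgroup of $W$ which preserves $\Lambda$ and the set $S_L$ of simple roots of $L$. The polynomial $\dd$ is invariant up to sign under $W_X$ and under $\lambda\mapsto-\lambda$; for the latter, use the longest element of $W_L$.

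A continuous character of $A_X$ is a pair $\chi=(\lambda,\lambda')\in\fa^*\times\fa^*$ with $\lambda-\lambda'\in\Lambda$. It belongs to the unitary dual $\widehat{A_X}$ when $\lambda'=-\bar\lambda$. For $\mu\in\Lambda$ we write $\chi\mu=(\lambda+\mu,\lambda')$ and $\chi\bar\mu=(\lambda,\lambda'+\mu)$. If $e$ is an affine function of $\lambda$ with integral linear part, then $e'$ is the same function of $\lambda'$, and $[z]^e=z^e\bar z^{e'}$. ``Very general'' means outside a countable union of proper algebraic subsets.

Let $\mathscr D(X)\subset L^2(X)$ be the space of smooth, compactly supported half-densities. On $X^\circ$ we have the half-density
\[
\Delta_\chi=\chi(a)\,|da\wedge du|,
\]
where $da$ and $du$ are invariant holomorphic volume forms. If $X$ is quasi-affine, it extends to a meromorphic family of distributions on $X$ (\S\ref{sscont}). We set
\[
\M_\chi\phi(g)=\langle\Delta_\chi,g\phi\rangle,\qquad\text{so that}\quad \M_\chi:\mathscr D(X)\to I(\chi^{-1}).
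\]

\subsection{Statement of the theorem}

\begin{theorem}\label{main}
Let $X$ be a quasi-affine spherical homogeneous space over $\CC$.
\begin{enumerate}
\item The family $\dd(\lambda)\M_\chi$ is holomorphic near $\widehat{A_X}$. For a suitable Haar measure $d\chi$, and all $\phi\in\mathscr D(X)$,
\begin{equation}\label{planch}
\|\phi\|^2=\int_{\widehat{A_X}}\|\dd(\lambda)\M_\chi\phi\|^2\,d\chi .
\end{equation}
\item The morphisms $\M_\chi$ induce an isomorphism of unitary representations
\[
L^2(X)\simeq\int_{\widehat{A_X}/W_X}I(\chi)\,d\chi .
\]
\end{enumerate}
If $X$ is not quasi-affine, $L^2(X)$ still embeds in $\int_{\widehat{A_X}}I(\chi)\,d\chi$.
\end{theorem}

Whenever the dual group of \cite{SV} is defined, it has maximal torus $\check A_X$ and Weyl group $W_X$, and the Arthur $\SL_2$ is principal in $\check L$. The Weil group of $\CC$ is $\CC^\times$, so the classes of tempered parameters into $\check G_X$ are the points of $\widehat{A_X}/W_X$. The Arthur parameter attached to $\chi$ factors through $\check L$, where it is the parameter of the unitary character $\chi$ of $L$. Its packet for $G$ is therefore obtained by unitary induction, and contains the constituents of $I(\chi)$; cf.\ \cite{ABV,MR}. Hence:

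\begin{corollary}
The relative local Langlands conjecture \eqref{conj} holds for every spherical variety over $\CC$. A complex spherical variety of positive rank has no discrete series.
\end{corollary}

\subsection{The factorial case}\label{sscolors}

Replace $G$ by a finite cover with simply connected derived group. Choose a homomorphism from $H$ to a torus $S$ which is surjective on character groups, and embed $H$ in $G\times S$ as its graph. Then
\begin{equation}\label{cover}
\hat X=H\backslash(G\times S)\longrightarrow X
\end{equation}
is an $S$-torsor, $\hat X$ is spherical with the same little Weyl group, and $\Pic\hat X=0$. We will descend from $\hat X$ to $X$ in \S\ref{ssend}. \emph{Until then we assume that $\Pic X=0$.} In particular, $X$ is quasi-affine.

Every color ($B$-stable prime divisor) $D$ now has an equation $f_D$. So the linear forms $v_D(\mu)=\operatorname{ord}_Df_\mu$ on $\fa^*$ are linearly independent. Let $\cone$ be the set of their nonzero linear combinations with nonnegative coefficients. Let $\Lambda^+$ be the set of $\mu$ for which $f_\mu$ is regular, and $V_\mu\subset\CC[X]$ the module that it generates.

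We recall the following from \cite{Lu,Br}. A simple root $\alpha\notin S_L$ moves
\begin{itemize}
\item two colors, with $\check\alpha=v_D+v_{D'}$ on $\fa^*$, if $\alpha$ is a spherical root;
\item one color, with $\check\alpha=2v_D$, if $2\alpha$ is a spherical root;
\item one color, with $\check\alpha=v_D$, otherwise.
\end{itemize}
The form $da\wedge du$ has a pole of order $m_D$ along $D$, where $m_D=1$ in the first two cases and $m_D=\langle2\rho_P,\check\alpha\rangle$ in the third. In particular,
\begin{equation}\label{coroots}
\check\beta|_{\fa^*}\in\cone\quad\text{for every root $\beta$ of $U$.}
\end{equation}

A nowhere vanishing volume form $\omega$ on $X$ is a $G$-eigenform. We may write $\omega=f_{2\varrho}\,da\wedge du$, with $\varrho-\rho_P$ orthogonal to all roots. We use $|\omega|$ to identify functions with half-densities. Up to a smooth, nowhere vanishing factor,
\begin{equation}\label{powers}
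\Delta_\chi=\prod_D[f_D]^{a_D},\qquad a_D=v_D(\lambda)-\tfrac12m_D .
\end{equation}

We will often use the following observation:
\begin{equation}\label{kodaira}
\text{if $j$ is an integer with $1\le j\le m_D/2$, then $a_D+j$ divides $\dd(\lambda)$.}
\end{equation}
Only the third case above matters. There, let $P_1\supset P$ be the parabolic with simple roots $S_L\cup\{\alpha\}$. The Fano variety $P\backslash P_1$ has index $m_D$. Its Hilbert polynomial, evaluated at $a_D$, is a factor of \eqref{weyl}, and it vanishes at $-1,\dots,1-m_D$ by Kodaira's theorem.

\section{Eigendistributions and multiplication by functions}\label{sec:eigen}

\subsection{Meromorphic continuation}\label{sscont}

A \emph{hyperplane} will mean a set of characters of the form
\begin{equation}\label{hyp}
\HH=\{\lambda-\lambda'=m,\ \theta(\lambda)=c,\ \theta(\lambda')=c'\},
\end{equation}
where $m\in\Lambda$, $\theta\ne0$ is a real linear form, and $c,c'\in\RR$ satisfy $c-c'=\theta(m)$. A \emph{band} is a set on which $\Rea(\lambda+\lambda')$ is bounded.

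\begin{lemma}\label{cont}
The family $\Delta_\chi$ continues meromorphically. There are finitely many pairs $(\theta,b)$, with $\theta\in\cone$ integral and $b\in\frac12\Z$, such that each polar divisor is a hyperplane \eqref{hyp} with $c+b,\,c'+b\in\Z_{<0}$ for one of these pairs.

For each band there is a polynomial $q\neq0$ such that $q(\lambda)\langle\Delta_\chi,\phi\rangle$ is holomorphic and rapidly decreasing on the band, uniformly for $\phi$ in a bounded subset of $\mathscr D(X)$.
\end{lemma}

\begin{proof}
On a log resolution of the colors, \eqref{powers} times the Jacobian is locally a unit times a product of factors $[z]^e$. The nonconstant exponents have the form $e=\theta(\lambda)+b$ with $\theta\in\cone$, and the constant ones are nonnegative. The distribution $[z]^e$ on $\CC$ has simple poles where $e,e'\in\Z_{<0}$, and no others. The identity $(e+1)\cdots(e+N)[z]^e=\partial_z^N(z^N[z]^e)$ gives $q$, and a polynomial bound on the band. Since $\Delta_\chi$ is a $T$-eigendistribution, replacing $\phi$ by its derivatives along $T$ turns this bound into rapid decay.
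\end{proof}

\subsection{Functional equations}

Let $\ZZ$ be the algebra of invariant holomorphic differential operators on $X$. We use two theorems of Knop \cite{K1,K2,K3}. First, the eigenvalue on $f_{\lambda-\varrho}$ defines a filtered isomorphism $\ZZ\simeq\CC[\fa^*]^{W_X}$. We will speak of the $\ZZ$-character $\lambda$. Second, the general fiber of the map $T^*X\to\fa^*/W_X$ given by the symbols is a single orbit $L_0\backslash G$, which the moment map sends to the coadjoint orbit of $\lambda$.

\begin{lemma}\label{support}
Let $w\in W$ map $S_L$ to a set of simple roots, and let $P'$ be the corresponding standard parabolic. There is a $B$-orbit $Y_w$ with the following property, for very general $\lambda$. Let $u$ be a distribution on an open subset of $X$, with $\ZZ$-character $\lambda$, on which the holomorphic action of $\mathfrak p'$ is by $w\lambda-\rho_{P'}$. Then $u$ is supported on $\overline{Y_w}$, and $u=0$ if it is supported on $\overline{Y_w}\smallsetminus Y_w$. We have $Y_1=X^\circ$.
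\end{lemma}

\begin{proof}
The equations satisfied by $u$ define a cyclic module $\mathcal L$ over $\mathcal D_X[\lambda]$. Filter this ring by giving $\lambda$ degree one. The symbols of the equations cut out a conic subvariety $\mathcal W\subset T^*X\times\fa^*$. Its fiber over $\lambda=0$ has dimension at most $\dim X$, because $B$ has finitely many orbits. Since $\mathcal W$ is conic, the same holds for all fibers. By Knop's second theorem, the general fiber is a single $P'$-orbit. Thus $\mathcal W$ has exactly one component of dimension $\dim X+\dim\fa^*$, and all others are smaller. Define $\overline{Y_w}$ to be the closure of the projection of this component to $X$.

By Bernstein's inequality over $\CC(\lambda)$, a module whose characteristic variety has dimension less than $\dim X+\dim\fa^*$ is $\CC[\lambda]$-torsion. This applies to $\mathcal L$ on the complement of $\overline{Y_w}$. It also applies to the quotient of $\mathcal L$ by the relation $F^N=0$, where $F$ is a regular function vanishing on $\overline{Y_w}\smallsetminus Y_w$ but not on $Y_w$. Both assertions follow. Taking $u=\Delta_\chi$ shows that $Y_1=X^\circ$.
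\end{proof}

Let $w\in W_X$. The standard intertwining operator $I(w\chi^{-1})\to I(\chi^{-1})$ is a product of $\SL_2$-operators, attached to the roots $\beta$ of $U$ inverted by $w$. It is invertible when none of the corresponding numbers $\langle\lambda+\rho_L,\check\beta\rangle$ is an integer, hence generically, by \eqref{coroots}. Its composition with $\M_{w\chi}$ is given by a $P$-eigendistribution with $\ZZ$-character $\lambda$. On $X^\circ$ this is a multiple of $\Delta_\chi$, and by Lemma \ref{support} the same is true on $X$. We obtain the functional equation
\begin{equation}\label{FE}
\M_\chi=B_w(\chi)\,\M_{w\chi},
\end{equation}
where $B_w(\chi)$ is a nonzero meromorphic multiple of the standard operator.

\subsection{A telescoping identity}\label{sstel}

Let $\I(\lambda)$ be the (twisted) holomorphic line bundle on $P\backslash G$ whose local sections satisfy $\varphi(pg)=p^{\rho_P-\lambda}\varphi(g)$. The product $\I(\lambda)\otimes\I(-\lambda)$ is the canonical bundle, and transposes of differential operators refer to this pairing. A holomorphic differential operator $\I(\lambda)\to\I(\lambda+\mu)$ acts on smooth sections, and maps $I(\chi^{-1})$ to $I((\chi\mu)^{-1})$.

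The kernel of $\M_\chi$ is $\Delta_\chi(xg^{-1})$. On the open $G$-orbit $\mathcal O\simeq L_0\backslash G$ of $X\times P\backslash G$, it is locally the product of a holomorphic factor $k_\lambda$ and an antiholomorphic factor depending only on $\lambda'$. The product $k_\lambda k_{-\lambda}$ is an invariant volume form on $\mathcal O$, independent of $\lambda$.

Let $V\subset\CC[X]$ be a finite-dimensional submodule, and $\epsilon:X\to V^*$ the evaluation map. Grade $V^*$ by the inner product of its weights with a general element of $\Lambda^+$. This filters $V^*\otimes\I(\lambda)$ by invariant subbundles. The graded pieces are sums of irreducible homogeneous bundles, indexed by the $L$-constituents of $V^*$. The Casimir eigenvalues on two constituents of different degrees differ by a nonconstant affine function of $\lambda$. So the filtration is split by invariant differential operators. They are rational in $\lambda$, and their denominators are products of affine forms with rational coefficients. For general $\lambda$, non-isomorphic $L$-constituents give different infinitesimal characters, by \eqref{coroots}.

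We call \emph{relevant} the summands $\I(\lambda+\mu_i)$ with $\mu_i\in\Lambda$, and denote their projections and inclusions by
\[
p_i(\lambda):V^*\otimes\I(\lambda)\to\I(\lambda+\mu_i),\qquad \iota_i(\lambda):\I(\lambda+\mu_i)\to V^*\otimes\I(\lambda).
\]
The component of $\epsilon\otimes k_\lambda$ in any summand is $G$-invariant, so it is given by an $L_0$-fixed vector of the corresponding $L$-constituent. Only relevant summands have such vectors. Hence there are rational functions $c_i(\lambda)$, with denominators as above, such that
\begin{equation}\label{first}
p_i(\epsilon\otimes k_\lambda)=c_i\,k_{\lambda+\mu_i},\qquad \epsilon\otimes k_\lambda=\sum_ic_i\,\iota_i\,k_{\lambda+\mu_i}.
\end{equation}

Moving the finite-dimensional factor to the other side gives operators
\[
p_i^\flat:\I(\lambda)\to V\otimes\I(\lambda+\mu_i),\qquad \iota_i^\flat:V\otimes\I(\lambda+\mu_i)\to\I(\lambda).
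\]
The dimension polynomial enters through the identity
\begin{equation}\label{trace}
\iota_i^\flat\,p_j^\flat=\delta_{ij}\,\frac{\dd(\lambda+\mu_i)}{\dd(\lambda)}\qquad\text{when }\mu_i=\mu_j .
\end{equation}
To see it, note that the left side is an invariant operator on $\I(\lambda)$, hence a scalar, rational in $\lambda$. For $\lambda-\varrho$ deep in $\Lambda^+$, the space of global sections of $\I(\lambda)$ has dimension $\dd(\lambda)$. On global sections we have $\operatorname{tr}(\iota_i^\flat p_j^\flat)=\operatorname{tr}(p_j\iota_i)=\delta_{ij}\dd(\lambda+\mu_i)$. Such $\lambda$ are Zariski dense, which proves \eqref{trace}.

Define the bilinear form
\[
J_\chi(\phi,\phi')=\int_{P\backslash G}\M_\chi\phi\cdot\M_{\chi^{-1}}\phi'.
\]

\begin{proposition}\label{telescope}
For $F\in V$ and $\phi,\phi'\in\mathscr D(X)$, put
\[
C_i(\chi)=\dd(\lambda)c_i(\lambda)\int_{P\backslash G}\langle F,\iota_i(\lambda)\M_{\chi\mu_i}\phi\rangle\cdot\M_{\chi^{-1}}\phi'.
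\]
Then
\[
\dd(\lambda)J_\chi(F\phi,\phi')=\sum_iC_i(\chi),\qquad
\dd(\lambda)J_\chi(\phi,F\phi')=\sum_iC_i(\chi\mu_i^{-1}).
\]
\end{proposition}

\begin{proof}
Multiply \eqref{first} by the antiholomorphic factor. When all exponents in \eqref{powers} have large real part, the result is an identity of functions on $X\times G$, with as many derivatives as we wish. It then holds for all $\chi$ by continuation. This gives the first formula.

For the second, evaluate $p_i,\iota_i,c_i$ at $\lambda-\mu_i$. By \eqref{trace} and a count of multiplicities, the projection of $V\otimes\I(\lambda)$ onto its relevant summands is
\[
\sum_i\frac{\dd(\lambda-\mu_i)}{\dd(\lambda)}\,p_i^\flat\iota_i^\flat .
\]
Its transpose is the corresponding projection of $V^*\otimes\I(-\lambda)$, which fixes $\epsilon\otimes k_{-\lambda}$. I claim that
\begin{equation}\label{transp}
{}^tp_i^\flat(\epsilon\otimes k_{-\lambda})=c_i\,k_{\mu_i-\lambda}.
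\end{equation}
Trivialize the line bundles over $\mathcal O$ by the kernels $k$. Then $p_i(\epsilon\otimes\cdot)$ becomes an invariant differential operator $E$ on $\mathcal O$, with $E1=c_i$. The claim is that the constant ${}^tE1$ also equals $c_i$. Since $L_0$ is reductive, $\mathcal O$ has a compact real form, and integration over that form gives $E1={}^tE1$. This proves \eqref{transp}, and therefore
\[
\dd(\lambda)\,\epsilon\otimes k_{-\lambda}=\sum_i\dd(\lambda-\mu_i)\,c_i\;{}^t\iota_i^\flat\,k_{\mu_i-\lambda}.
\]
Continue this identity as before, and pair it with $F$ and $\phi'$. Then multiply by $\M_\chi\phi$ and integrate by parts on $P\backslash G$.
\end{proof}

We need more information on one of the terms.

\begin{lemma}\label{cartan}
Let $V=V_\mu$, and let $i$ be the index with $\mu_i=\mu$. If $\theta\in\cone$ and $c\ge0$, then $\dd(\lambda)c_i(\lambda)\iota_i(\lambda)$ has no pole along $\theta(\lambda)=c$.
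\end{lemma}

\begin{proof}
Take $p_i$ to be the pairing with the highest weight vector $f_\mu$. Then $c_i=1$, and $p_i^\flat$ is the inclusion of a subbundle $\I(\lambda)\subset V\otimes\I(\lambda+\mu)$. By \eqref{trace}, $\dd(\lambda)\iota_i^\flat$ is $\dd(\lambda+\mu)$ times the invariant retraction onto this subbundle. The denominators of the retraction are the differences of Casimir eigenvalues
\[
2(\lambda,\kappa)+2(\rho_L,\kappa)+(\kappa,\kappa),
\]
where $\mu-\kappa$ is the lowest weight of another $L$-constituent of $V$. Here $\kappa$ is $L$-dominant, and is a sum of positive roots, not all in $L$. By \eqref{coroots}, $(\cdot,\kappa)\in\cone$. If this form is constant on $\theta(\lambda)=c$, its value there is a positive multiple of $c$, and the displayed expression is positive.
\end{proof}

\section{Location of the poles}\label{sec:poles}

\subsection{Statement and first reductions}

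\begin{theorem}\label{poles}
Let $\HH$ be a hyperplane \eqref{hyp} with $\theta\in\cone$ and $c'\ge0$. Then $\dd(\lambda')\Delta_\chi$ has no pole along $\HH$. The same holds with $\lambda$ and $\lambda'$ interchanged.
\end{theorem}

The second assertion is the complex conjugate of the first. Suppose that $\HH$ is a counterexample to the first. Since $\Delta_\chi=f_\mu\Delta_{\chi\mu^{-1}}$ for $\mu\in\Lambda^+$, the translate $\HH\mu^{-1}$ is also one. We may therefore take $c$ as negative as we like, keeping $\theta$ and $c'$ fixed. Call a counterexample with $c\ll0$ \emph{bad}. By Lemma \ref{cont}, if $\HH$ is bad and $w\in W_X$, then
\begin{equation}\label{flip}
\Delta_{w\chi}\text{ has no pole along $\HH$, unless }w\theta\in\cone .
\end{equation}

\begin{proposition}\label{reflect}
If $\HH$ is bad and $\gamma$ is a spherical root, then $B_{s_\gamma}(\chi)$ is regular and invertible at very general points of $\HH$.
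\end{proposition}

We prove this in the next two subsections. According to the list of spherical roots, and of the sets $S_L$ compatible with them \cite[Table 1]{Wa}, \cite[\S1.1]{BL}, there are three possibilities. Only the roots in the support of $\gamma$ are numbered.
\begin{enumerate}
\item[(I)] $\gamma$ is a simple root, or its support moves exactly one color.
\item[(II)] $\gamma=\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n$ is of type $C_n$, $n\ge3$, and the roots of its support outside $S_L$ are $\alpha_1,\alpha_2$.
\item[(III)] $\gamma=\alpha_1+\dots+\alpha_n$ is of type $A_n$, $B_n$ ($n\ge2$) or $G_2$, with $\alpha_1$ long, and the roots of its support outside $S_L$ are $\alpha_1,\alpha_n$.
\end{enumerate}

\subsection{Cases (I) and (II)}

Let $\mathcal D_\gamma$ be the set of colors moved by the support of $\gamma$. Let $f$ be the product of the equations of the other colors, and $X'=\{f\ne0\}$. The stabilizer of $X'$ is a parabolic $Q=MU_Q$. By the local structure theorem \cite{K2}, $X'\simeq Z\times U_Q$, where $Z$ is a smooth, quasi-affine, spherical $M$-variety. Its Borel-stable prime divisors come from $\mathcal D_\gamma$, so its open $M$-orbit $Z^\bullet$ has complement of codimension at least two. Its spherical roots are those of $X$ whose support lies in $M$ \cite{K5}.

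Let $\nu\in\fa^*$ be annihilated by all $v_D$, $D\in\mathcal D_\gamma$. Then $|f_\nu|^2$ is a smooth, invertible $Q$-eigenfunction on $X'$. Computing the scalar in \eqref{FE} on $X'$, we see that it is unchanged when $\chi$ is translated by $(\nu,\nu)$. The same is true of the parameters of the standard operator. This proves the proposition, unless $\theta$ is a combination of the $v_D$ with $D\in\mathcal D_\gamma$.

Suppose that it is such a combination. We will show that $\HH$ is not a counterexample. First, the order of the pole along $\HH$ can be read off on $X'$. Indeed, suppose that the leading Laurent coefficient $u_\chi$, $\chi\in\HH$, vanishes on $X'$. Locally in $X$ and in $\chi$ it is then killed by some $|f|^{2N}$. But $|f|^{2N}u_\chi$ is the value of $u$ at a translate of $\chi$ within $\HH$, so $u$ would vanish identically. It remains to look at the singularities of the colors of $Z$.

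In case (I), $\gamma$ is the only spherical root of $Z$. By the classification in rank one \cite{Ak,Wa}, $Z^\bullet$ is affine, so $Z=Z^\bullet$. The colors have the same singularities as the corresponding divisors in $(P\cap M)\backslash M$, which are as follows.
\begin{itemize}
\item Reduced points of $\mathbb P^1$ (type $A_1$), or a smooth hyperplane section of a quadric (types $A_1\times A_1$, $B_n$, $D_n$, $G_2$, and the exceptional root of $B_3$). The poles are simple, with $a_D'\in\Z_{<0}$, and \eqref{kodaira} applies.
\item In type $C_n$, the isotropic planes in $\CC^{2n}$ whose projection to a fixed symplectic plane is singular. The equation is a $2\times2$ determinant, that is, a nondegenerate quadratic form in $2k=4$ local coordinates.
\item In type $F_4$, the divisor $x_{11}=0$ in the projective variety of traceless hermitian octonionic $3\times3$ matrices of rank one. Near its singular locus the equation is the norm of an octonion, a nondegenerate quadratic form in $2k=8$ local coordinates.
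\end{itemize}
The Bernstein polynomial of such a quadratic form is $(a+1)(a+k)$. In the last two cases, the poles therefore have $a_D'\in\Z_{<0}$. They are at most simple for $a_D'>-k$, and at most double otherwise. On the other hand, $m_D$ is $2n-1$, resp.\ $11$, and \eqref{weyl} is divisible by
\[
\prod_{j=1}^{2n-3}(a_D+j)\prod_{j=2}^{2n-2}(a_D+j),\qquad\text{resp.}\qquad\prod_{j=1}^{10}(a_D+j)\prod_{j=4}^{7}(a_D+j).
\]
These factors cancel all poles with $a_D'\ge-m_D/2$.

In case (II), compatibility with $S_L$ allows $Z$ at most one more spherical root. Up to scaling, it is $\alpha_1$, $2\alpha_1$, or $\alpha_1+\beta$ with $\beta$ the root of an additional factor $\SL_2$. By \cite{Wa} (or the uniqueness theorem of \cite{Lo}), the stabilizer is, modulo the center and factors acting trivially, $H_1\times\Sp_{2n-2}$. Here $H_1$ is a Borel subgroup of $\Sp_2$, a torus, its normalizer, or a diagonal $\SL_2$. In the last three cases $Z^\bullet$ is affine. In the first, its affine closure is, up to a torus factor, the tautological vector bundle over the variety of symplectic planes in $\CC^{2n}$. In all cases $Z$ is open in the affine closure.

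Choose a symplectic basis $x,y$ of the plane. The coordinates $(x_1,y_1,x_2,y_2)$ define a submersion on the space of such bases. The color moved by $\alpha_2$ has equation $x_1y_2-x_2y_1$. In the four cases, the colors moved by $\alpha_1$ have equations
\[
tx_1+t'y_1;\qquad x_1\text{ and }y_1;\qquad x_1y_1;\qquad x_1,
\]
where $t,t'$ are fiber coordinates on the vector bundle. Blowing up $x_1=y_1=0$ gives a normal crossings divisor, in which components that meet give non-proportional linear forms. So all poles are simple. Those coming from the colors are covered by \eqref{kodaira}. The exceptional divisor has exponent $\check\eta(\lambda)-n+1$, where $\eta=2\varepsilon_1$ is the highest root of $C_n$. It gives poles at integers $\check\eta(\lambda')\le n-2$. The roots $2\varepsilon_1$ and $\varepsilon_1\pm\varepsilon_j$, $j\ge3$, contribute the factor $\prod_{|j|\le n-2}(\check\eta(\lambda)+j)$ to $\dd(\lambda)$. This completes cases (I) and (II).

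\subsection{Case (III)}

Here we compute $B_s$, where $s=s_\gamma$. Write $\doteq$ for equality up to a nowhere vanishing holomorphic factor, and set
\[
\gf(e)=\Gamma(1+e)/\Gamma(-e').
\]
This function has simple poles where $e,e'\in\Z_{<0}$, and zeros where $e,e'\in\Z_{\ge0}$. The Fourier transform of $[z]^{-1-e}$ on $\CC$ is $\doteq\gf(e)^{-1}[z]^e$. On $\CC^n$, the Fourier transform takes homogeneous functions of degree $(d,d')$ to those of degree $(-n-d,-n-d')$. It is regular unless $d$ and $d'$ are both integers $\le-n$, and it is invertible when $d\notin\Z$; see \cite{GGV}.

Since $\langle\gamma,\check\alpha_1\rangle=1$, and distinct spherical roots do not form acute angles, $\alpha_1$ moves a single color $D_1$, with $v_{D_1}=\check\alpha_1$ and $m_{D_1}=n$. Put $a=a_{D_1}$. Let $Q_1$ be the parabolic with simple roots $S_L\cup\{\alpha_1\}$. Under $Q_1$, the function $y_1=f_{D_1}$ generates the standard representation of $\SL_n$, with weight basis $y_1,\dots,y_n$. The other $f_D$ are $Q_1$-eigenfunctions.

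Let $w=s_{\alpha_{n-1}}\cdots s_{\alpha_1}$, so that $w\gamma=\alpha_n$. The intertwining operator for $w^{-1}$ has kernel $[\langle\cdot,\cdot\rangle]^a$ on $\mathbb P^{n-1}$. It is $\doteq\gf(a)$ times the Fourier transform from degree $-n-a$ to degree $a$. Applying its inverse to $\Delta_\chi$, we get an eigendistribution which on the open $Q_1$-orbit is
\begin{equation}\label{DeltaY}
\Delta^w_\chi\doteq\delta(y_1)\cdots\delta(y_{n-1})\,[y_n]^{a+n-1}\prod_{D\ne D_1}[f_D]^{a_D},
\end{equation}
with the unit suppressed as in \eqref{powers}. By Lemma \ref{support}, the support of $\Delta^w_\chi$ is the closure of an orbit $Y$, which is open in $\{y_1=\dots=y_{n-1}=0\}$.

The functions $y_1,\dots,y_{n-1}$ are invariant under the $\SL_2$ of the root $\alpha_n$. So the right side of \eqref{DeltaY} continues meromorphically to a distribution near the whole orbit $YP_{\alpha_n}$, where it satisfies the same differential equations. By Lemma \ref{support} again, \eqref{DeltaY} holds there.

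For $x\in Y$, consider the functions $y_n(xg^{-1})$ and $f_D(xg^{-1})$, $D\neq D_1$, of $g\in\SL_2$. They are binary forms, and the first has degree $k=-\langle\alpha_{n-1},\check\alpha_n\rangle$. They do not vanish on the open orbit of a subgroup of $\operatorname{PGL}_2$ on $\mathbb P^1$, so they are monomials in two linear forms $z_+,z_-$. Thus the kernel \eqref{DeltaY} is, along $\SL_2$,
\[
[z_+]^{e_+}[z_-]^{e_-},\qquad e_\pm=k_\pm(a+n-1)+\sum_{D\ne D_1}k_{D,\pm}\,a_D,
\]
with nonnegative integer coefficients and $k_++k_-=k$. Let $\theta_\pm$ be the linear part of $e_\pm$.

Since $s=w^{-1}s_{\alpha_n}w$, equation \eqref{FE} says that the symplectic Fourier transform in $(z_+,z_-)$ takes $\Delta^w_{s\chi}$ to a multiple of $\Delta^w_\chi$. Hence neither exponent is identically zero, since otherwise the transform would be supported on a line. Moreover, $e_\pm(s\chi)=-1-e_\mp(\chi)$. It follows that
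\[
\theta_\pm\in\cone,\qquad s\theta_\pm=-\theta_\mp,\qquad\theta_++\theta_-=\check\gamma,\qquad\theta_\pm(\gamma)=1,
\]
and that
\begin{equation}\label{Bs}
B_s(\chi)\doteq\frac{\gf(a)\,\gf(e_+)\,\gf(e_-)}{\gf(a(s\chi))}\;\mathcal F_1\mathcal F_2\mathcal F_3 .
\end{equation}
The $\mathcal F_i$ are induced from Fourier transforms whose sources have degrees $-n-a$, $-2-e_+-e_-$ and $a(s\chi)$, respectively.

The operator \eqref{Bs} is regular and invertible at very general points of $\HH$, unless $\theta$ is proportional to one of
\[
\check\alpha_1,\qquad\check\gamma-\check\alpha_1,\qquad\theta_+,\qquad\theta_-,\qquad\check\gamma .
\]
Suppose that it is. We again show that $\HH$ is not a counterexample. These five forms lie in $\cone$ and are permuted by $-s$. So $\M_{s\chi}$ is regular along $\HH$, by \eqref{flip}. Each $\mathcal F_i$ is regular, because the holomorphic degree of its source is either nonconstant on $\HH$ or very large. If $a(s\chi)$ is constant on $\HH$, then $a'(s\chi)\le-n/2<0$, so the denominator in \eqref{Bs} does not vanish. It therefore suffices to show that $\dd(\lambda')\gf(a)\gf(e_+)\gf(e_-)$ is regular along $\HH$. The pole of $\gf(a)$ is covered by \eqref{kodaira}.

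If $n=2$, the values of $e_+$ and $e_-$ at $\lambda=0$ are nonpositive, with sum $-1$. As $c'\ge0$, a pole of $\gf(e_+)$, say, requires $e_+(0)=-1$ and $c'=0$. Then all $k_{D,-}$ vanish, $\gf(e_-)$ is regular, and $\theta$ is proportional to $\check\alpha_2+k_+\check\alpha_1$. This is a coroot, because $0\le k_+\le k$, and it is not proportional to $\check\alpha_1$ on $\fa^*$. So the pole is simple, and $\dd(\lambda')$ vanishes on $\HH$.

If $n\ge3$, the root $\alpha_n$ is not orthogonal to $S_L$. So it moves a single color $D_n$, with $v_{D_n}=\check\alpha_n$. Using $\theta_\pm(\gamma)=1$ we get, after relabeling,
\[
e_-=a+n-1,\qquad e_+=(k-1)(a+n-1)+a_{D_n}.
\]
If $e_-$ is constant on $\HH$, then $e_-'\ge n/2-1>0$, and it gives no pole. In type $A_n$ we have $e_+=a_{D_n}$, and \eqref{kodaira} applies. In type $B_n$, the roots $\varepsilon_1+\varepsilon_j$, $j\geq2$, contribute $\prod_{j=1}^{n-1}(e_++j)$ to $\dd(\lambda)$, while $e_+(0)=-n/2$. In both types, $\theta_+$ is not proportional to $\check\alpha_1$, so the poles are simple and are cancelled. Proposition \ref{reflect} is proved.\qed

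\subsection{Proof of Theorem \ref{poles}}

We need a lemma on behavior at infinity. Let $K$ be a maximal compact subgroup of $G$ such that $K\cap T$ is maximal compact in $T$. Let $\bar\ZZ$ be the algebra of invariant antiholomorphic differential operators.

\begin{lemma}\label{leading}
Let $\Pi\subset C^\infty(X)$ be a nonzero Harish-Chandra module of generalized matrix coefficients, with $\bar\ZZ$-character $\lambda'$. There is a $w\in W_X$ such that, for every $\mu\in\Lambda^+$, the span of $\overline{V_\mu}\cdot\Pi$ has a nonzero quotient with generalized $\bar\ZZ$-character $w\lambda'+\mu$.
\end{lemma}

\begin{proof}
By \cite[\S5]{KKS}, the functions $\psi\in\Pi$ have convergent expansions
\[
\psi(x_0t)=\sum t^\xi\,\bar t^{\xi'}\,q_{\xi,\xi'}(\psi,\log|t|)
\]
when $t\in T$ and $|t^\alpha|$ is large for all simple roots $\alpha$. The $q_{\xi,\xi'}$ are polynomials, and the $\xi+\xi'$ lie in a finite set minus sums of positive roots. The expansions are not all zero, since $\Pi$ consists of real-analytic functions and is stable under differentiation. Among the exponents which occur, choose $(\xi,\xi')$ with $\Rea\langle\xi+\xi',\check\rho\rangle$ maximal.

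Since $X^\circ$ is open, an operator $E\in\ZZ$ is given at $x_0$ by an element $\sum_\sigma E_\sigma$ of $U(\mathfrak b)$. Here $E_\sigma$ has weight $\sigma$, a sum of positive roots, and $E_0\in U(\mathfrak t)$. By invariance,
\[
(\bar E\psi)(x_0t)=\sum_\sigma\bar t^{-\sigma}(\bar E_\sigma\psi)(x_0t).
\]
By maximality, only $\sigma=0$ contributes to the coefficient $q_{\xi,\xi'}$. The value of $E_0$ at a point $\nu\in\fa^*$ is the eigenvalue of $E$ on $f_\nu$. Hence $\psi\mapsto q_{\xi,\xi'}(\psi)$ defines a quotient of $\Pi$ with generalized $\bar\ZZ$-character $\xi'+\varrho$. So $\xi'+\varrho=w\lambda'$ for some $w\in W_X$.

Finally, $\mu$ is the highest weight of $V_\mu$, and $f_\mu(x_0t)=t^\mu$. Therefore $(\xi,\xi'+\mu)$ is a maximal exponent of the module $\overline{V_\mu}\cdot\Pi$, to which the same computation applies.
\end{proof}

Now let $\HH$ be bad, and let $k$ be the order of the pole of $\Delta_\chi$ along it. By Proposition \ref{reflect}, \eqref{FE} and \eqref{flip}, every $w\HH$ with $w\in W_X$ is bad, with the same $k$. In particular, $W_X\theta\subset\cone$. So no nontrivial element of $W_X$ fixes $\ker\theta$ pointwise, for it would send $\theta$ to $-\theta$.

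Put $z=\theta(\lambda')-c'$, and let $u\ne0$ be the value of $z^k\Delta_\chi$ at a very general point $\chi\in\HH$. Let $\Pi$ be the space of Poisson transforms $\int_K\varphi(g)\,gu\,dg$, with $\varphi$ a $K$-finite function. This is a nonzero quotient of a degenerate principal series, and Lemma \ref{leading} applies to it. By Proposition \ref{reflect}, $\Pi$ does not change when $(\chi,\HH)$ is replaced by a $W_X$-conjugate. So we may assume that $w=1$ in the lemma.

Choose $\mu\in\Lambda^+$ with $\theta(\mu)$ so large that $\Delta_{\chi\bar\mu}$ is regular along $\HH$. For $F\in V_\mu$, the conjugate of \eqref{first} gives a finite decomposition
\[
\bar F\Delta_\chi=\sum_{\nu\in\Lambda}T_\nu(\chi),
\]
where $T_\nu$ is a combination of derivatives of $\Delta_{\chi\bar\nu}$ along $G$, and has $\bar\ZZ$-character $\lambda'+\nu$. By what was said about $\ker\theta$, these characters are distinct at a very general point of $\HH$. Hence each $T_\nu$ is obtained from $\bar F\Delta_\chi$ by an element of $\bar\ZZ$ which depends regularly on $\chi$. Thus the $z^kT_\nu$ are regular, and their values at $z=0$ are the $\bar\ZZ$-eigencomponents of $\bar Fu$.

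By the conjugate of Lemma \ref{cartan}, $\dd(\lambda')T_\mu$ is regular. As $k$ exceeds the order of vanishing of $\dd(\lambda')$, the value of $z^kT_\mu$ at $z=0$ is zero. This holds for all $F\in V_\mu$. So $\overline{V_\mu}\cdot\Pi$ lies in a finite sum of eigenspaces with characters different from $\lambda'+\mu$. This contradicts Lemma \ref{leading}, and proves Theorem \ref{poles}.\qed

\section{The Plancherel decomposition}\label{sec:planch}

\subsection{The spectral integral}

A polar hyperplane which meets $\widehat{A_X}$ has $c=-c'$, and $\dd(\lambda)$ and $\dd(\lambda')$ vanish along it to the same order. By Theorem \ref{poles}, $\dd(\lambda)\M_\chi$ is therefore holomorphic near $\widehat{A_X}$.

We will use Lemma \ref{cont} in the following form. If a function becomes rapidly decreasing on a band after multiplication by a polynomial, then it is itself rapidly decreasing on a smaller band, at any fixed positive distance from its own poles. This follows from the maximum principle. In particular,
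\[
\mathcal K(\phi,\phi')=\int_{\widehat{A_X}}\dd(\lambda)\dd(-\lambda')J_\chi(\phi,\phi')\,d\chi
\]
converges absolutely, and defines an invariant distribution on $X\times X$. The number $\mathcal K(\phi,\bar\phi)$ is the right side of \eqref{planch}.

\begin{proposition}\label{commute}
For $F\in\CC[X]$, we have $\mathcal K(F\phi,\phi')=\mathcal K(\phi,F\phi')$.
\end{proposition}

\begin{proof}
Let $\Phi$ be the difference of the two integrands, and $\Psi_i=\dd(-\lambda')C_i$. By Proposition \ref{telescope},
\begin{equation}\label{tele}
\Phi(\chi)=\sum_i\bigl(\Psi_i(\chi)-\Psi_i(\chi\mu_i^{-1})\bigr).
\end{equation}
The poles of all these functions are hyperplanes \eqref{hyp} with $\theta$ in a finite set $\Theta$. After rescaling the elements of $\Theta$, we may assume that $c$ and $c'$ are always integers. I claim that, for some $N$:
\begin{enumerate}
\item[(a)] every pole of $\Phi$ has $cc'>0$;
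\item[(b)] every pole of $\Psi_i$ has $cc'>0$ or $|c|\le N$.
\end{enumerate}
For (a), we may take $\theta\in\cone$. If $c\le0\le c'$, then $\dd(\lambda')\M_\chi$ and $\dd(\lambda)\M_{\chi^{-1}}$ are both regular, by Theorem \ref{poles}. The case $c'\le0\le c$ is symmetric.

For (b), the rational coefficients in $C_i$ depend only on $\lambda$, so their poles have bounded $c$. For the other poles, take $\theta\in\cone$. If $c<-N$ and $c'\ge0$, then $\M_{\chi^{-1}}$ is regular by Lemma \ref{cont}, and $\dd(\lambda')\M_{\chi\mu_i}$ by Theorem \ref{poles}. If $c>N$ and $c'\le0$, the two factors exchange roles.

We now choose a contour. Subdivide the arrangement $\{\ker\theta\}_{\theta\in\Theta}$ in $\fa^*_\RR$ into a complete simplicial fan, and fix a generator $g_j$ of each ray. On each cone of the fan, define
\[
\tau\Bigl(\sum x_jg_j\Bigr)=\sum\max(x_j-R,0)\,g_j .
\]
Then $\tau(m)-m$ is bounded, and $\theta(\tau(m))$ lies between $0$ and $\theta(m)$ for each $\theta\in\Theta$. Given $N'$, we can take $R$ so large that
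\begin{equation}\label{collapse}
|\theta(m)|\le N'\ \Longrightarrow\ \theta(\tau(m))=0 .
\end{equation}
Take $N'>2N+3+2\max|\theta(\mu_i)|$. Fix $\varepsilon\in\fa^*_\RR$ with $0<|\theta(\varepsilon)|<\frac12$ for all $\theta\in\Theta$, and put
\[
\sigma(m)=\varepsilon-\tfrac12\tau(m).
\]
For $m\in\Lambda$ and $\sigma\in\fa^*_\RR$, write $\int_{m,\sigma}$ for the integral over $\{\lambda-\lambda'=m,\ \Rea\lambda'=\sigma\}$. The integral over $\widehat{A_X}$ is $\sum_m\int_{m,-m/2}$. All the deformations below take place in one band, and stay at a fixed positive distance from the poles. So they are justified, and all sums converge absolutely.

First move $\sigma$ along the segment from $-m/2$ to $\sigma(m)$. If $\theta(m)\ge0$, say, then $\theta(\sigma)<\frac12$ and $\theta(m+\sigma)>-\frac12$ on this segment. By (a), no pole of $\Phi$ is met. Together with \eqref{tele}, this gives
\begin{equation}\label{shift}
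\int_{\widehat{A_X}}\Phi=\sum_m\int_{m,\sigma(m)}\Phi=\sum_i\sum_m\Bigl(\int_{m,\sigma(m)}\Psi_i-\int_{m,\sigma(m+\mu_i)}\Psi_i\Bigr),
\end{equation}
provided that $\Psi_i$ is regular on the contours on the right.

In fact, $\Psi_i$ has no pole for any $\sigma$ on the segment from $\sigma(m)$ to $\sigma(m+\mu_i)$. To see this, let $\theta\in\Theta$. If $\theta$ vanishes on both $\tau(m)$ and $\tau(m+\mu_i)$, then $\theta(\sigma)=\theta(\varepsilon)\notin\Z$ on the whole segment. Otherwise $|\theta(m)|>N'-|\theta(\mu_i)|$, by \eqref{collapse}. Say that $\theta(m)>0$. Then, on the segment,
\[
\theta(\sigma)<\tfrac12,\qquad\theta(m+\sigma)>\tfrac12\bigl(\theta(m)-|\theta(\mu_i)|-1\bigr)>N+1,
\]
and (b) excludes a pole. Hence every bracket in \eqref{shift} is zero.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{ssend}

Suppose first that $\Pic X=0$. By Proposition \ref{commute} and complex conjugation, the distribution $\mathcal K$ is annihilated by all the functions $F(x)-F(y)$ and $\bar F(x)-\bar F(y)$, with $F\in\CC[X]$. Since $X$ is quasi-affine, these generate the ideal of the diagonal. So $\mathcal K(\phi,\phi')$ is a distribution on $X$ applied to $\phi\phi'$. By invariance it is $C\int_X\phi\phi'$, for a constant $C$. The constant is positive, because $\mathcal K(\phi,\bar\phi)$ is the integral of a nonnegative function which, for some $\phi$, is not almost everywhere zero. Rescaling $d\chi$ gives \eqref{planch}.

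Now let $X$ be arbitrary, and consider the torsor \eqref{cover}. We have $A_X=A_{\hat X}/S$, and $\M_\chi(s\phi)=\chi(s)^{-1}\M_\chi\phi$ for $s\in S$ and $\phi\in\mathscr D(\hat X)$. Formula \eqref{planch} for $\hat X$ thus expresses the test function $s\mapsto\langle s\phi,\phi\rangle$ on $S$ as the Fourier transform of a continuous, integrable function on $\widehat S$. Fourier inversion at the trivial character gives
\[
\int_S\langle s\phi,\phi\rangle\,ds=\int_{\widehat{A_X}}\|\dd(\lambda)\M_\chi\phi\|^2\,d\chi .
\]
The left side is the squared norm of the push-forward of $\phi$ to $X$, and push-forward maps $\mathscr D(\hat X)$ onto $\mathscr D(X)$. This embeds $L^2(X)$ in $\int_{\widehat{A_X}}I(\chi^{-1})\,d\chi$, which is the last assertion of the theorem.

Assume, finally, that $X$ is quasi-affine. Then some regular $B$-eigenfunction on $X$ vanishes on all colors, so no element of the cone $\cone$ of $\hat X$ vanishes on the lattice of $X$. Consequently, the family $\M_\chi$ for $\hat X$ restricts to the one for $X$. It is generically regular and nonzero there, and the standard intertwining operators are generically invertible. This proves (1), and shows that \eqref{FE} holds for $X$.

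For almost all $\chi\in\widehat{A_X}$, no root of $U$ is integral on $\lambda+\rho_L$, so $I(\chi^{-1})$ is irreducible \cite{SpV}. By \eqref{FE}, the hermitian forms $\|\M_{w\chi}\phi\|^2$, $w\in W_X$, are then positive multiples of one another. So \eqref{planch} defines an isometric embedding
\[
L^2(X)\hookrightarrow\int_{\widehat{A_X}/W_X}I(\chi^{-1}),
\]
for a measure in the Lebesgue class.

It remains to see that the embedding is onto. Almost every isomorphism class occurs at only finitely many points $\chi_1,\dots,\chi_r$ of $\widehat{A_X}/W_X$, by infinitesimal characters. The orthogonal projection onto the image decomposes over the unitary dual of $G$. If it were not the identity then, on a set of positive measure, the morphisms $\M_{\chi_1},\dots,\M_{\chi_r}$ would be linearly dependent after identification of their targets. But a unitary character is determined by its $\lambda$, so the pullbacks of these morphisms to $\hat X$ have distinct $\ZZ$-characters. They are therefore independent. This proves (2), and the theorem.\qed

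\end{document}
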